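# On Manin's conjecture for del Pezzo threefolds and fourfolds of degree four

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper proves the upper bound predicted by the Manin conjecture, with no loss of $B^\varepsilon$ or of logarithms, for non-singular intersections of two quadrics in $\mathbb P^5$ or $\mathbb P^6$ that lie on a split quadric. It is deduced that a pair of diagonal quadratic forms in seven variables has $O(B^3)$ common integer zeros of size at most $B$, under an explicit condition which holds for 100% of such pairs.

## 1. Introduction

Let $X\subset\mathbb P^n$ be a non-singular complete intersection of two quadrics over $\mathbb Q$, with $n\ge4$, and let $H$ be the usual height on $\mathbb P^n(\mathbb Q)$. We are concerned with the counting function
$$N_X(B)=\#\{x\in X(\mathbb Q):H(x)\le B\}.$$
When $n\ge5$ the Picard group of $X$ is generated by the hyperplane class, and the anticanonical class is $n-3$ times this generator. If $X(\mathbb Q)\neq\emptyset$, the Manin conjecture [11] therefore predicts that $N_X(B)\sim cB^{n-3}$, once a thin set has been removed.

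Progress has been made at the two ends of the range of $n$. For surfaces, de la Bretèche and Browning established the conjecture for a non-split singular example [2] and for a non-singular example [3]. Browning and Sofos [7] found the order of magnitude for non-singular quartic del Pezzo surfaces with a conic bundle. For large $n$ the circle method gives an asymptotic formula. Birch [1] needs 13 variables, Munshi [17] needs 11, and Li, Rydin Myerson and Vishe [16] need 10, or 9 under the generalised Lindelöf hypothesis. Cook [10] handles diagonal forms in 9 variables.

The cases $n=5$ and $n=6$ fall between these methods. There is no conic bundle on $X$. Moreover, square-root cancellation on the minor arcs would only give $B^{(n+1)/2}$, which exceeds $B^{n-3}$.

Call a non-singular quadratic form in six or seven variables *split* if it vanishes on a subspace of dimension three over the ground field. Our main result is the following.

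**Theorem 1.** *Let $n\in\{5,6\}$, and suppose that the pencil of quadrics through $X$ contains a split form over $\mathbb Q$. Then*
$$N_X(B)\ll_X B^{n-3}.$$

No points have been removed here, and the result is unconditional. The bound is attained when $n=5$ and $X$ contains a rational line, or when $n=6$ and $X$ contains a rational plane.

For $n=5$ the varieties in Theorem 1 are the classical quadratic line complexes. For $n=6$ the hypothesis is much weaker than it looks, as our second result shows.

**Theorem 2.** *Let $a_1,\dots,a_7,b_1,\dots,b_7\in\mathbb Z$, and put*
$$\delta_i=-\prod_{j\ne i}(a_ib_j-a_jb_i).$$
*Suppose that no product over a non-empty proper subset of $\delta_1,\dots,\delta_7$ is a square, zero included. Then the system*
$$a_1x_1^2+\dots+a_7x_7^2=b_1x_1^2+\dots+b_7x_7^2=0$$
*has $O_{\mathbf a,\mathbf b}(B^3)$ integer solutions with $\max|x_i|\le B$. The hypothesis holds for 100% of $(\mathbf a,\mathbf b)\in\mathbb Z^{14}$, ordered by size.*

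An example is $\mathbf a=(7,-11,13,-17,19,-23,29)$ with $b_i=ia_i$. For comparison, the classical argument through Hölder's inequality gives $O_\varepsilon(B^{7/2+\varepsilon})$.

These results fall short of the full conjecture. We obtain neither an asymptotic formula nor, in general, a matching lower bound.

In [2] the rational points are lifted to a torsor. Here they are lifted to a projective bundle over $X$, which has the conic bundle structure that $X$ lacks. The planes on the split quadric are parametrised by spinors $y$, and they cut out conics on $X$. In §2 we show that every point of height $B$ lies on such a conic with $|y|\ll B^{1/2}$. There are $O(B^{n-3})$ of these conics, so we must prove that they contain $O(1)$ points on average. This is done for the non-singular conics in §§3 and 4. The singular conics are treated in §5, by bounding their contribution in terms of $N_X$ itself. Theorem 2 is deduced in §6.

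Several ingredients have precedents. For $n=5$ the family of conics goes back to Kummer and Klein, and is closely tied to the work of Narasimhan and Ramanan [18]. Covering a conic by lattices and convex bodies follows Browning and Heath-Brown [5]. The use of local solubility to remove logarithms is the idea of Browning and Sofos [7], and our sieve argument is modelled on that of Shiu [22]. The argument in §6 is of the type introduced in [6] and [14]. Conics have also been used to study the Hasse principle for these varieties, by Salberger [20], by Colliot-Thélène [9], and in the recent preprint [23].

Throughout, $|\cdot|$ is the Euclidean norm. The height $H(W)$ of a rational subspace $W$ is the determinant of its lattice of integer points. Implied constants may depend on $X$ and $\varepsilon$.

## 2. A covering family of conics

A rational change of variables alters heights by a bounded factor. We may therefore assume that $X$ is given by $Q_0=Q=0$, where $Q$ has an integral Gram matrix and
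$$Q_0(x)=w^2+\mathbf u\cdot\mathbf v,\qquad x=(w,\mathbf u,\mathbf v)\in\mathbb Z\times\mathbb Z^3\times\mathbb Z^3.$$
When $n=5$ it is understood that $w=0$.

Let $\mathbb O\cong\mathbb Z^8$ be Zorn's algebra of split octonions $y=(\alpha,\mathbf a,\mathbf b,\beta)$, with multiplicative norm $N(y)=\alpha\beta-\mathbf a\cdot\mathbf b$. We identify $x$ with $(w,\mathbf u,\mathbf v,-w)$. Then
$$xy=\big(w\alpha+\mathbf u\cdot\mathbf b,\ \ w\mathbf a+\beta\mathbf u-\mathbf v\times\mathbf b,\ \ \alpha\mathbf v-w\mathbf b+\mathbf u\times\mathbf a,\ \ \mathbf v\cdot\mathbf a-w\beta\big),\tag{2.1}$$
and we have the identities
$$x(xy)=Q_0(x)y,\qquad (xy)\bar y=N(y)x.\tag{2.2}$$

For $n=6$ let $\mathcal Y\subset\mathbb P^7$ be the quadric $N=0$. For $n=5$ let $\mathcal Y$ be either of the spaces $\{\mathbf b=0,\beta=0\}$ and $\{\alpha=0,\mathbf a=0\}$. Our estimates will be applied to both. We write
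$$k=\dim\mathcal Y,\qquad m=2n-6.$$
In all sums, $y$ runs over primitive integer vectors representing points of $\mathcal Y$.

For $y\ne0$ with $N(y)=0$, put $\Pi_y=\{x:xy=0\}$. By (2.2), $Q_0$ vanishes on $\Pi_y$, so $\dim\Pi_y\le3$. On the other hand, right multiplication by $y$ has totally isotropic image, and so has rank at most $4$. Hence $\dim\Pi_y=3$ over every field, and $\Pi$ is a subbundle over $\mathbb Z$. When $n=5$, (2.1) shows that $w$ vanishes on $\Pi_y$. It is classical [8, Chapters III and IV] that, in characteristic zero, $y\mapsto\Pi_y$ identifies $\mathcal Y$ with a component of the variety of planes on $Q_0=0$. There is only one component when $n=6$.

If $\mathbf b=0$ and $\beta=0$, the non-zero Plücker coordinates of $\Pi_y$ are $\alpha^2,\alpha a_i,a_ia_j$, up to sign. The Plücker class therefore pulls back to $\mathcal O(2)$ on the quadric $N=0$. Thus the lattice $\Lambda_y$ of integer points in $\Pi_y$ satisfies
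$$\det\Lambda_y\asymp|y|^2.\tag{2.3}$$

Conversely, let $x\neq0$ satisfy $Q_0(x)=0$, over a field of characteristic other than $2$, and put $S_x=\{y:xy=0\}$. Polarising (2.2) gives an $x'$ such that $x(x'y)+x'(xy)=y$ for all $y$. Hence $S_x$ is both the kernel and the image of left multiplication by $x$. It has dimension $4$, and $N$ vanishes on it by (2.2). When $n=5$, (2.1) shows that $S_x$ is the direct sum of two planes, one in each of our two coordinate spaces.

**Lemma 1.** *Every non-zero integer zero $x$ of $Q_0$ lies in some $\Pi_y$ with $|y|\ll|x|^{1/2}$.*

*Proof.* Let $y$ be a shortest non-zero integer vector in $S_x$, and put $\lambda=|y|$. When $n=5$ it lies in one of the two coordinate spaces. The map $z\mapsto xz$ is injective on the integer vectors with $|z|<\lambda/2$, of which there are $\gg\lambda^8$. Their images lie in $S_x$, have length $O(\lambda|x|)$, and are $\lambda$-separated. Hence $\lambda^8\ll|x|^4$. ∎

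We next show that the conics $Q|_{\Pi_y}=0$ degenerate no worse than the universal conic does.

**Lemma 2.** *Let $y$ be a geometric point of $\mathcal Y$ in characteristic zero, and let $R$ be the radical of $Q|_{\Pi_y}$. Then differentiating $Q|_\Pi$ and restricting to $R$ gives a surjection $T_y\mathcal Y\to\operatorname{Sym}^2R^\vee$.*

*Proof.* Write $Q(x)=\langle\theta x,x\rangle$, where $\langle\,,\rangle$ is the bilinear form of $Q_0$ and $\theta$ is self-adjoint. Since $X$ is non-singular, $\theta$ has distinct eigenvalues [19]. The image of our map contains the forms $\langle\theta x,\xi x\rangle$, for all skew-adjoint $\xi$.

If the map is not surjective, these forms are all annihilated by a non-zero tensor $\sum r_j\otimes r_j$ with $r_j\in R$. Put $s(x)=\sum\langle r_j,x\rangle r_j$. Then $\operatorname{tr}(s\theta\xi)=0$ for every skew-adjoint $\xi$, so $s\theta$ is self-adjoint. Thus $s$ commutes with $\theta$, and is diagonalisable. But $s^2=0$, since $Q_0$ vanishes on $R$. Hence $s=0$, a contradiction. ∎

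By spreading out, Lemma 2 also holds in characteristic $p$ for all large $p$.

For each place $v$ we define numbers $1\ge\sigma_{1,v}\ge\sigma_{2,v}\ge\sigma_{3,v}\ge0$, depending on $y\in\mathcal Y(\mathbb Q_v)$.

- If $v=p$, they are $p^{-a},p^{-b},p^{-c}$, where $p^a,p^b,p^c$ are the elementary divisors of the Gram matrix of $Q$ on the $\mathbb Z_p$-points of $\Pi_y$.
- If $v=\infty$, they are the absolute values of the eigenvalues of $Q|_{\Pi_y}$, divided by the operator norm of $Q$. They are Lipschitz functions of $y/|y|$.

Let $\Delta(y)$ be the determinant of the Gram matrix of $Q$ on $\Lambda_y$. If $\Delta(y)\ne0$, then (2.3) gives
$$|\Delta(y)|\ll|y|^4,\qquad\prod_v\sigma_{1,v}\sigma_{2,v}\sigma_{3,v}\asymp|y|^{-4}.\tag{2.4}$$
Let $\mu_p$ be the probability measure on $\mathcal Y(\mathbb Z_p)$ that is uniform modulo each power of $p$. Let $\mu_\infty$ be a smooth positive probability measure on $\mathcal Y(\mathbb R)$.

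**Lemma 3.** *Uniformly in $v$ and in $1\ge t_1\ge t_2\ge t_3>0$, we have*
$$\mu_v\{\sigma_{i,v}\le t_i\text{ for }i=1,2,3\}\ll t_1^3t_2^2t_3.$$

*Proof.* Consider first the symmetric $j\times j$ matrices with bounded entries, for $j\le3$. Those whose singular values are at most $s_1\ge\dots\ge s_j$ have measure $O(s_1^js_2^{j-1}\cdots s_j)$. Indeed, after one of finitely many changes of basis, the top left entry is comparable to the largest entry. The first row then lies in a set of measure $O(s_1^j)$. The Schur complement is a translate of the lower block, and its singular values are comparable to the remaining ones. The claim follows by induction.

Near a point of $\mathcal Y(\mathbb Q_v)$ where $Q|_\Pi$ has corank $j$, split off a non-degenerate block of size $3-j$. By Lemma 2, the Schur complement defines a submersion to the symmetric $j\times j$ matrices. Compactness now proves the lemma for any fixed $v$.

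For large $p$, the points of corank $j$ form a proportion $O(p^{-j(j+1)/2})$ of $\mathcal Y(\mathbb F_p)$. On each of the corresponding residue discs, the Schur complement is uniformly distributed among the symmetric matrices divisible by $p$. Its total distribution therefore has bounded density, which gives the uniformity. ∎

For odd $p$, put $\chi_p(y)=1$ if $Q|_{\Pi_y}$ defines a pair of distinct $\mathbb F_p$-lines modulo $p$. Put $\chi_p(y)=-1$ if it defines a pair of conjugate lines, and $\chi_p(y)=0$ otherwise. The next lemma accounts for the absence of logarithms in Theorem 1.

**Lemma 4.** *We have $\int\chi_p\,\mathrm d\mu_p=O(p^{-3/2})$.*

*Proof.* We may assume that $p$ is large. The conic attached to $y$ has $p+1+p\chi_p(y)$ points over $\mathbb F_p$, unless $Q$ vanishes on $\Pi_y$. The latter happens for a proportion $O(p^{-6})$ of $y$.

Each point of $X(\mathbb F_p)$ lies on $p+1$ of the planes $\Pi_y$ if $n=5$, and on $p^3+p^2+p+1$ of them if $n=6$. Deligne's theorem gives
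$$\#X(\mathbb F_p)=p^{n-2}\big(1+p^{-1}+O(p^{-3/2})\big),$$
and we have $\#\mathcal Y(\mathbb F_p)=p^k(1+p^{-1}+O(p^{-2}))$. The mean number of points on a conic is therefore $p+1+O(p^{-1/2})$. ∎

## 3. Counting on a single conic

We begin with a form of Jarník's bound.

**Lemma 5.** *Let $\Gamma\subset\mathbb R^3$ be a lattice, and let $\mathcal K$ be a symmetric convex body of volume $V\det\Gamma$. Then the non-zero vectors of $\Gamma\cap\mathcal K$ represent $O(1+V^{1/3})$ points on any non-singular conic. The implied constant is absolute.*

*Proof.* After a linear transformation we may assume that $\mathcal K\subset[-1,1]^3$ and $\det\Gamma\gg V^{-1}$. It suffices to treat vectors whose last coordinate is largest in modulus. Map these to $(x_1/x_3,x_2/x_3)$. Any three distinct images are non-collinear, and so span a triangle of area $\gg V^{-1}$.

The images are the vertices of at most two convex polygons. A convex $j$-gon in $[-1,1]^2$ has bounded perimeter and bounded total exterior angle. Hence some three consecutive vertices span an area $O(j^{-3})$, and the lemma follows. ∎

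Suppose that $\Delta(y)\ne0$. With $a,b,c$ as above, we define
$$g_p=p^{\lfloor(a+b)/2\rfloor},\qquad
\nu_p=\begin{cases}1+\chi_p(y),&\text{if $p$ is odd and }p\,\|\,\Delta(y),\\ a+b+c+1,&\text{otherwise.}\end{cases}$$
We also define $g_\infty=(\sigma_{1,\infty}\sigma_{2,\infty})^{-1/2}$ and $\nu_\infty=\log(3/\sigma_{3,\infty})$. Let
$$g(y)=\prod_vg_v,\qquad\nu(y)=\prod_v\nu_v.$$
Then $g(y)\ge1$, and $\nu(y)\ll|y|^\varepsilon$ by (2.4).

**Lemma 6.** *If $\Delta(y)\ne0$, the number of primitive $x\in\Lambda_y$ with $Q(x)=0$ and $|x|\le B$ is*
$$\ll\nu(y)\big(1+g(y)B|y|^{-2}\big).$$

*Proof.* Let $p$ be odd. We claim that the non-trivial zeros of $Q$ in $\Lambda_y\otimes\mathbb Z_p$ lie in at most $\nu_p$ sublattices of index at least $p^{a+b+c}g_p^{-3}$. Write the form as $u_1p^ax_1^2+u_2p^bx_2^2+u_3p^cx_3^2$, with units $u_i$.

Suppose that $b-a$ is even. Then $x_1=p^{(b-a)/2}x_1'$, and $p^{c-b}$ divides $u_1x_1'^2+u_2x_2^2$. This confines $(x_1',x_2)$ to at most $c-b+1$ lattices of index at least $p^{c-b}$. The total index is at least $p^{c-(a+b)/2}$, as claimed. If $(a,b,c)=(0,0,1)$ and $\chi_p(y)=-1$, there are no non-trivial zeros.

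Suppose that $b-a$ is odd. The first two terms have different valuations, so both are divisible by $p^c$. This defines a lattice of index $p^{c-(a+b-1)/2}$. After division by $p^c$, the form has rank two modulo $p$ on this lattice. Its zeros therefore lie in two sublattices of index $p$, and the claim follows again.

For $p=2$, diagonalise on a lattice that contains $\Lambda_y\otimes\mathbb Z_2$ with bounded index. The same argument then proves the claim up to constant factors.

At the real place, diagonalise in an orthonormal basis, and write $\sigma_i=\sigma_{i,\infty}$. A zero of length at most $B$ has $x_1=(\sigma_2/\sigma_1)^{1/2}x_1'$, where
$$x_1',x_2\ll B,\qquad x_1'^2\pm x_2^2\ll B^2\sigma_3/\sigma_2.$$
This plane region is covered by $O(\nu_\infty)$ symmetric parallelograms of area $O(B^2\sigma_3/\sigma_2)$. So the zeros lie in $O(\nu_\infty)$ symmetric convex bodies of volume
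$$\ll B^3\sigma_1\sigma_2\sigma_3g_\infty^3\asymp B^3g_\infty^3|\Delta(y)|(\det\Lambda_y)^{-2}.$$

On combining all the places we obtain $O(\nu(y))$ pairs $(\Gamma,\mathcal K)$, each with $V\ll(Bg(y)/\det\Lambda_y)^3$. The result follows from Lemma 5 and (2.3). ∎

## 4. The main assault

The object of this section is the estimate
$$\sum_{\substack{Y/2<|y|\le Y\\ \Delta(y)\ne0}}\nu(y)g(y)\ll Y^m.\tag{4.1}$$
When $g(y)$ is large we will save a power of $Y$ by the geometry of numbers. The remaining $y$ will be handled by a sieve.

### 4.1. Conics close to a double line

A *cell of level $(q,G)$* is the set of $y$ that have a given image in $\mathcal Y(\mathbb Z/q\mathbb Z)$, and for which $y/|y|$ lies in a given ball of radius $1/G$.

**Lemma 7.** *Let $n=6$. There is a constant $c_0$ such that any $M$ cells, whose levels satisfy $qG\ge c_0Y$, together contain $O(M^{2/3}Y^{2+\varepsilon})$ vectors with $|y|\le Y$.*

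*Proof.* Let $y,y'$ be two such vectors in one cell. We have $y'\equiv\lambda y\pmod q$ for a unit $\lambda$. On expanding $N(y'-\lambda y)$, we see that $q^2$ divides the bilinear pairing of $y$ and $y'$. In the same way, this pairing is $O(Y^2/G^2)$. It therefore vanishes if $c_0$ is large. So the vectors of the cell span a totally isotropic subspace $W$, of dimension $j\le4$.

The lattice that they generate has cyclic image modulo $q$, and so has determinant at least $q^{j-1}H(W)$. Any $j$ of the vectors span a volume $O(Y^j/G^{j-1})$. If we choose $j$ that maximise this volume, all the others have coordinates in $[-1,1]$ with respect to them. Hence the cell contains $O(Y/H(W))$ vectors.

Put $L=Y^2M^{-1/3}$. The cells with at most $L$ vectors contribute at most $M^{2/3}Y^2$. For the others we have $H(W)\ll Y/L$. Since $W$ is spanned by integer vectors of length at most $Y$, it contains $O(Y^j/H(W))$ such vectors.

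The anticanonical class of the variety of totally isotropic $j$-spaces is $7-j$ times the Plücker class. By the theorem of Franke, Manin and Tschinkel [11] on flag varieties, there are $O(T^{7-j+\varepsilon})$ such spaces of height at most $T$. We may assume that $L\ge1$, since otherwise the case $j=1$ of this bound already suffices. The remaining cells now contribute
$$\ll\sum_{j\le4}Y^{j+\varepsilon}(Y/L)^{6-j}\ll Y^{6+\varepsilon}L^{-2},$$
as required. ∎

**Lemma 8.** *Let $0<\eta<1$. The terms with $g(y)>Y^\eta$ contribute $O(Y^{m-\eta/3+\varepsilon})$ to (4.1).*

*Proof.* Put $d_v=\sigma_{1,v}^{-1}$ and $e_v=g_v/d_v$, and let $d,e$ be their products over all places. We have $\sigma_{2,v}\le d_v^{-1}e_v^{-2}$, so that $d^3e^4\ll Y^4$ by (2.4). It suffices to treat a dyadic range $d\asymp D$, $e\asymp E$, with
$$DE\gg Y^\eta,\qquad D^3E^4\ll Y^4.$$
There are $O(Y^\varepsilon DE)$ ways to fix all the $d_p,e_p$, together with dyadic ranges for $d_\infty,e_\infty$. Fix one, and put $q=\prod_pg_p$.

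At each place we have $\sigma_{1,v}\le d_v^{-1}$ and $\sigma_{2,v}\le g_v^{-1}$. By Lemma 3 these conditions have measure $O(d_v^{-6}e_v^{-3})$. At the finite places they depend only on $y$ modulo $q$. At the real place they are preserved, up to constants, by a displacement of size $O(1/g_\infty)$. Hence, for any $G\gg g_\infty$, our vectors are covered by
$$O\big(Y^\varepsilon(qG)^kD^{-6}E^{-3}\big)$$
cells of level $(q,G)$.

When $n=6$ we take $qG\asymp\max\{Y,DE\}$, with a large enough constant. The total number of cells is then
$$M\ll Y^\varepsilon(Y^6D^{-5}E^{-2}+DE^4).$$
By Lemma 7 the contribution to (4.1) is
$$\ll Y^{6+\varepsilon}D^{-7/3}E^{-1/3}+Y^{2+\varepsilon}D^{5/3}E^{11/3}\ll Y^{6-\eta/3+\varepsilon}+Y^{17/3+\varepsilon}.$$

When $n=5$, Lemma 2 shows that $Q$ vanishes on no $\Pi_y$. Thus $D\ll1$ and $E\ll Y$. Taking $qG\asymp E$ gives $O(Y^\varepsilon E)$ cells. Each is contained in $q$ cosets of $q\mathbb Z^4$ and in a tube of radius $O(Y/G)$, and so has $O(Y^4/E^3)$ vectors. The contribution is therefore $O(Y^{4+\varepsilon}/E)$. ∎

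### 4.2. The sieve

We require the following standard estimate. There are constants $A\ge1$ and $0<\delta<1$ such that, for any box $\mathcal B\subset[-2,2]^8$, any $q\ge1$ and any $\Omega\subset\mathcal Y(\mathbb Z/q\mathbb Z)$, we have
$$\#\{y\in Y\mathcal B:\ y\bmod q\in\Omega\}=\lambda(\mathcal B)\mu(\Omega)Y^m+O(q^AY^{m-\delta}).\tag{4.2}$$
Here $\mu=\prod_p\mu_p$, and $\lambda$ is a constant multiple of the Leray measure on the affine cone over $\mathcal Y$. For $n=5$ this is elementary. For $n=6$ it follows from Möbius inversion and the circle method for a non-singular quadratic form in eight variables; see [1], and [15] for the polynomial dependence on coefficients. The classes in $\Omega$ receive equal weight because $\mathcal Y$ is smooth over $\mathbb Z$.

We choose parameters in the following order.

1. Put $\tau=\delta/20$.
2. Let $\vartheta>0$ be small in terms of $A$ and $\delta$, and put $z=Y^\vartheta$ and $C=2^{10/\vartheta}$.
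3. Let $P_0\ge(2C)^{10}$ be so large that $\mu_p\{p\mid\Delta\}\le1/2$ for all $p>P_0$.
4. Put $\eta=\frac12\min\{\tau,\vartheta/P_0\}$.

By Lemma 8 we may assume that $g(y)\le Y^\eta$. Any set of $O(Y^{m-2\eta})$ vectors may then be discarded.

**The real place.** Cover the points of the cone with norm between $1/2$ and $1$ by cubes from a grid of side $Y^{-\tau}$. Discard the cubes that contain a point with $\sigma_{3,\infty}\le cY^{-\tau}$, where $c$ is a large constant. By Lemma 3 and (4.2), this removes $O(Y^{m-\tau})$ vectors.

On each remaining cube, $\nu_\infty g_\infty$ is $O(Y^{2\tau})$ and varies by a bounded factor. Let $w(y)$ be its supremum on the cube containing $y/Y$, and put $w(y)=0$ if there is no such cube. Lemma 3 shows that $\nu_\infty g_\infty$ is integrable. Hence (4.2) gives
$$\sum_{y\bmod q\in\Omega}w(y)=\mathcal X\mu(\Omega)+O(q^AY^{m-\delta/2}),\qquad\mathcal X\ll Y^m.\tag{4.3}$$

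**The local means.** Put $F_p=\nu_pg_p$ and $v_p=v_p(\Delta)$. By Lemma 3, the exponents $(a,b,c)$ occur with measure $O(p^{-3a-2b-c})$. It follows that
$$\mu_p\{v_p\ge j\}\ll p^{-j},\qquad\mu_p\{g_p\ge p^j\}\ll(j+1)p^{-6j},\tag{4.4}$$
and that the integral of $F_pp^{v_p/10}$ over $\{v_p\ge2\}$ is $O(p^{-3/2})$. On using Lemma 4, we find that
$$\int F_pp^{sv_p}\,\mathrm d\mu_p=1+O\Big(\frac{p^s-1}{p}+p^{-3/2}\Big)\qquad(0\le s\le1/10).\tag{4.5}$$

**Factorisation of the discriminant.** By (4.2) and (4.4), we may discard those $y$ for which $p^{v_p}>z^{1/P_0}$ for some $p\le P_0$. We may also discard those for which $p^{v_p}>z^2$ for some $p\le z$.

Let $P$ be the least prime not exceeding $z$ such that $\prod_{p\le P}p^{v_p}>z$. If there is none, put $P=z$. Define
$$r=\prod_{p\le P}p^{v_p},\qquad t=\prod_{p>P}g_p,$$
and let $u\ge1$ be the integer such that $z^{1/(u+1)}<P\le z^{1/u}$. Then $P>P_0$, $r\le z^3$ and $t\le z$. Moreover $r>z$ if $u\ge2$. For large $Y$, the integer $\Delta/r$ has at most $10u/\vartheta$ prime factors, counted with multiplicity. Hence
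$$\nu(y)g(y)\le C^u\,t\,w(y)\prod_{p\mid r}F_p(y).$$

Fix $u,r,t$. We retain only the following information about $y$:

- $v_p(\Delta)=v_p(r)$ for all $p\mid r$;
- $g_p\ge p^{v_p(t)}$ for all $p\mid t$;
- $p\nmid\Delta$ whenever $P_0<p\le z^{1/(u+1)}$ and $p\nmid r$.

The first two conditions, and the weights $F_p$ for $p\mid r$, depend only on $y$ modulo $r^2t^2$. We impose the third by an upper bound sieve of level $z$ and bounded dimension [12, Chapter 6], using (4.3). Since $C^u\le z$, the remainder terms total $O(z^{O_A(1)}Y^{m-\delta/2})$ over all $u,r,t$. This is $O(Y^m)$ if $\vartheta$ is small enough.

Let $f$ be the multiplicative function with $f(p^j)=\int_{v_p=j}F_p\,\mathrm d\mu_p$. By (4.4), the main term for given $u,r,t$ is
$$\ll\mathcal XC^ut^{-4}f(r)\prod_{\substack{P_0<p\le z^{1/u}\\ p\nmid r}}\mu_p\{p\nmid\Delta\}.$$
Here we have extended the product from $z^{1/(u+1)}$ to $z^{1/u}$, at the cost of a bounded factor. The sum over $t$ converges.

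To sum over $r$, put $s=u\log(2C)/\log z$. Then $s\le1/10$ since $z^{1/u}>P_0$, and $r^s\gg(2C)^u$. Also $p^s\le2C$ for $p\le z^{1/u}$. By (4.5), the total for a given $u$ is
$$\ll\mathcal X2^{-u}\prod_{p\le z^{1/u}}\Big(1+O\Big(\frac{s\log p}{p}+p^{-3/2}\Big)\Big)\ll\mathcal X2^{-u}.$$
Summing over $u$ completes the proof of (4.1).

## 5. Lines, and the proof of Theorem 1

In this section it is convenient to define $N_X(B)$ using the Euclidean norm. By Lemma 1, every point counted lies on a plane $\Pi_y$ with $|y|\ll B^{1/2}$. By Lemma 6 and (4.1), the planes with $\Delta(y)\ne0$ contribute
$$\ll\sum_{Y=2^j\ll B^{1/2}}Y^m(1+BY^{-2})\ll B^{n-3}.$$
There are $O(B^{n-3})$ planes in all. A pair of conjugate lines has only one rational point, so these conics also contribute $O(B^{n-3})$. It remains to treat the planes contained in $X$, and the conics that consist of rational lines.

A rational line $\ell$ contains $O(1+B^2/H(\ell))$ points of height at most $B$. If it contains two of them, then $H(\ell)\le B^2$.

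Suppose that $n=5$. Then $X$ contains no planes, and its lines are parametrised by a torsor under an abelian surface [18, 19]. By the Mordell–Weil theorem and Néron's estimate, there are $O(T^\varepsilon)$ rational lines of height at most $T$. The remaining points therefore number $O(B^2)$. This proves Theorem 1 for $n=5$.

Suppose from now on that $n=6$. By Lemma 2, $X$ contains only finitely many planes over $\overline{\mathbb Q}$, and these contribute $O(B^3)$. Call a rational line on $X$ *ordinary* if it lies in none of them. We put
$$\mathcal C(B)=1+\sup_{1\le B'\le B}N_X(B')/B'^3.$$

**Lemma 9.** *For large $B$ and $T\ll B$, there are $O(\mathcal C(B)T^{9/5})$ ordinary lines of height at most $T$.*

*Proof.* It suffices to count the lines $\ell$ with $T/2<H(\ell)\le T$. Choose a reduced basis $x_1,x_2$ for the integer points of $\ell$, so that $|x_1|\le|x_2|$ and $|x_1||x_2|\asymp T$.

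For $x\in X$, let $\mathcal T_x$ be the five-dimensional tangent space to the cone over $X$. The lines on $X$ through $x$ correspond to the common zeros of $Q_0$ and $Q$ in $\mathbb P(\mathcal T_x/x)$. These form a curve of degree at most $4$. Indeed, a surface would give a threefold of degree at most $2$ on $X$, contrary to the Lefschetz theorem.

Suppose first that $|x_1|\le T^{1/5}$. There are $O(\mathcal C(B)T^{3/5})$ choices for $x_1$. A linear component of the curve of lines through $x_1$ corresponds to a plane in $X$. The ordinary lines therefore lie on components of degree $2$, $3$ or $4$ in Plücker space. By Broberg [4], an irreducible curve of degree $j$ has $O(T^{2/j+\varepsilon})$ rational points of height at most $T$, uniformly in the curve. So this case contributes $O(\mathcal C(B)T^{8/5+\varepsilon})$.

Suppose next that $|x_1|>T^{1/5}$, so that $|x_2|\ll T^{4/5}$. Put $R=cT^{4/5}$, with $c$ a large constant. Then $\ell$ contains $\gg T^{3/5}$ primitive vectors with $R\le|x|\le2R$.

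Since $X$ is non-singular, $\nabla Q_0(x)\wedge\nabla Q(x)$ has length $\asymp|x|^2$ and bounded content. Thus $H(\mathcal T_x)\asymp|x|^2$. If four lines through $x$ of height at most $T$ were to span $\mathcal T_x$, we would have $|x|^2\ll|x|(T/|x|)^4$. This is false for large $c$. Hence all such lines correspond to points in a single plane of $\mathbb P(\mathcal T_x/x)$. At most four of them are ordinary, unless the two quadrics cut this plane in the same smooth conic.

We claim that this last case confines $x$ to a fixed surface $\Sigma\subset X$. In this case some form in the pencil vanishes on a four-dimensional space $U\subset\mathcal T_x$. That form is singular, and $U$ contains its vertex. Over $\mathbb C$ we may choose coordinates $\xi_0,\dots,\xi_6$ in which it is $Q'=\sum_{i\ge1}\phi_i\xi_i^2$, while another form in the pencil is $\sum_{i\ge0}\xi_i^2$. Here the $\phi_i$ are distinct and non-zero.

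Write $x=(\xi_0,\dots,\xi_6)$. As the vertex lies in $\mathcal T_x$, we have $\xi_0=0$. The space $U\cap\{\xi_0=0\}$ is maximal isotropic for $Q'$ in six variables. It is $Q'$-orthogonal to the vector $(\xi_i/\phi_i)_{i\ge1}$, and so it contains this vector. Hence
$$\xi_0=\sum_{i\ge1}\phi_i^{-1}\xi_i^2=\sum_{i\ge1}\xi_i^2=\sum_{i\ge1}\phi_i\xi_i^2=0.$$
These equations define a surface. We take $\Sigma$ to be the union of these surfaces over the seven singular forms.

The ordinary lines contained in $\Sigma$ are parametrised by finitely many points and non-linear curves, and so number $O(T^{1+\varepsilon})$. Every other line meets $\Sigma$ in $O(1)$ points. Double counting therefore bounds the number of remaining lines by
$$\ll T^{-3/5}N_X(2R)\ll\mathcal C(B)T^{9/5}.\qquad∎$$

Now suppose that $Q|_{\Lambda_y}=hL_1L_2$, where $L_1,L_2$ are primitive integral linear forms and $h$ is a non-zero integer. The corresponding lines have $H(\ell_i)=|L_i|\det\Lambda_y$. Since $|L_1||L_2|\ll1$, it follows that
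$$H(\ell_1)H(\ell_2)\ll|y|^4\ll B^2.$$
We may therefore assume that $H(\ell_1)\le c_1B$, for a suitable constant $c_1$.

By Lemma 9, the ordinary lines of height at most $c_1B$ contain $O(\mathcal C(B)B^{14/5})$ of our points. A line of greater height contains $O(B)$ points. It remains to count the planes $\Pi_y$ in which such a line can occur.

If $\ell_1$ is not ordinary, then $\Pi_y$ meets one of the planes of $X$ in a line. Such $y$ lie on a fixed projective variety of dimension at most $3$. By the trivial bound there are $O(B^2)$ of them with $|y|\ll B^{1/2}$.

Suppose that $\ell_1$ is ordinary. The planes $\Pi_y\supset\ell_1$ correspond to the zeros of the non-singular ternary form induced by $Q_0$ on $\ell_1^\perp/\ell_1$. The integer points of this quotient form a lattice of determinant $H(\ell_1^\perp)/H(\ell_1)\asymp1$. By (2.3), the relevant zeros have length $O(B/H(\ell_1))$. Lemma 5 shows that there are $O(B/H(\ell_1))$ of them. Summing over $\ell_1$ with Lemma 9 gives $O(\mathcal C(B)B^{9/5})$ planes.

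We have now shown that
$$N_X(B)\ll B^3+\mathcal C(B)B^{14/5}.$$
Thus there is a constant $c_2$ such that $N_X(B)/B^3\le c_2+\frac12\mathcal C(B)$ for all $B\ge1$. Since $\mathcal C$ is finite and non-decreasing, it is bounded. This completes the proof of Theorem 1.

## 6. Deduction of Theorem 2

The product of the $\delta_i$ over a non-empty proper subset $I$ is
$$\pm\prod_{i\in I,\ j\notin I}(a_ib_j-a_jb_i),$$
up to a square. This polynomial is square-free and non-constant. The hypothesis of Theorem 2 therefore fails only on a thin set, which has density zero [21, Chapter 13].

Assume the hypothesis. The $\delta_i$ are non-zero, so the variety is non-singular. Put
$$l_i(s,t)=a_is+b_it,\qquad F_{s,t}=\sum_{i=1}^7l_i(s,t)x_i^2.$$
By Theorem 1, summed over the common factor of the coordinates, it suffices to find a split form $F_{s,t}$ over $\mathbb Q$.

After changing the basis of the pencil, we may assume that no $a_i$ vanishes. Write $\theta_i=-b_i/a_i$ and $f(s)=\prod_i(s-\theta_i)$. Modulo squares we have
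$$\delta_i=-a_1\cdots a_7\cdot a_if'(\theta_i),$$
and this is the signed discriminant of the form $F_{\theta_i,1}$ of rank six. The product $\delta_1\cdots\delta_7$ is a square, and by hypothesis this is the only relation among the $\delta_i$.

**Lemma 10.** *For every place $v$, some $F_{s_v,t_v}$ is split over $\mathbb Q_v$.*

*Proof.* Over $\mathbb R$, let $(s,t)$ move along a semicircle to $(-s,-t)$. The signature is reversed, one sign at a time, and so it passes through $(3,4)$ or $(4,3)$.

Suppose that some $\delta_i$ is not a square in $\mathbb Q_p$. Near $(\theta_i,1)$ the form $\sum_{j\ne i}l_jx_j^2$ has a fixed isometry class. Since its signed discriminant is not a square, it is the sum of two hyperbolic planes and a binary form. We choose $(s,t)$ so that this binary form represents $-l_i(s,t)\neq0$.

Suppose finally that every $\delta_i$ is a square in $\mathbb Q_p$. Then $F_{s,t}$ is similar to $\sum_i(s-\theta_it)x_i^2/f'(\theta_i)$. We have $\sum_i\theta_i^j/f'(\theta_i)=0$ for $j\le5$. Hence this form vanishes whenever $x_i=h(\theta_i)$ for a polynomial $h$ of degree at most $2$. ∎

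We will use the following case of the theorem of Green, Tao and Ziegler [13]. Let $\psi_1,\dots,\psi_7$ be integral affine-linear forms in two variables, with pairwise non-proportional linear parts, whose product has no fixed prime divisor. Consider a non-empty open cone on which the linear parts are positive. For large $T$, it contains $\gg T^2(\log T)^{-7}$ integer points of size at most $T$ at which every $\psi_i$ is prime.

Let $S$ be a finite set of places containing $\infty$, the primes up to $7$, and the primes dividing $\prod_ia_i\delta_i$. Choose $(s_v,t_v)$ as in Lemma 10 for $v\in S$, integral at the finite places.

Restrict $(s,t)\in\mathbb Z^2$ to a narrow cone about $(s_\infty,t_\infty)$, and to a residue class that closely approximates the other $(s_v,t_v)$. On this set $l_i=m_i\psi_i$, where $m_i$ is a fixed $S$-unit and the $\psi_i$ satisfy the conditions above. We obtain $(s,t)$ with $l_i(s,t)=m_ip_i$, for distinct primes $p_i\notin S$. Moreover $l_i(s,t)/l_i(s_v,t_v)$ is a square in $\mathbb Q_v$ for each $v\in S$.

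The form $F_{s,t}$ is split at the places in $S$. It is unimodular, and hence split, at every other prime except $p_1,\dots,p_7$. At $p_i$ it is split precisely when $\epsilon_i=(\delta_i/p_i)$ equals $1$. By Hilbert reciprocity,
$$\epsilon_i=\prod_{v\in S}\big(\delta_i,l_i(s_v,t_v)\big)_v.\tag{6.1}$$
If $\epsilon_i=-1$, the anisotropic part at $p_i$ is ternary, so the even Clifford algebra of $F_{s,t}$ is ramified there. This algebra is unramified wherever $F_{s,t}$ is split, and it ramifies at an even number of places. Hence $\epsilon_1\cdots\epsilon_7=1$.

By our hypothesis and Dirichlet's theorem, there is a prime $q\notin S$ such that $(\delta_i/q)=\epsilon_i$ for all $i$. Adjoin $q$ to $S$, and take $(s_q,t_q)=q(s',t')$, where every $l_i(s',t')$ is a $q$-adic unit. Then $F_{s_q,t_q}$ is split over $\mathbb Q_q$, and the new factor in (6.1) is $\epsilon_i$.

On repeating the construction with these data, all seven symbols become $1$. The resulting form is split at every place, and so it is split over $\mathbb Q$ by the Hasse–Minkowski theorem. This completes the proof of Theorem 2.
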